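\documentclass[11pt]{amsart}

\usepackage{amssymb}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathcal{P}}
\DeclareMathOperator{\LO}{LO}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\rot}{rot}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Hyperbolic groups in which no positive cone is computable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a left-orderable hyperbolic group, an amalgam of two finitely generated free groups, in which no positive cone is represented by a recursively enumerable language. Its positive cones therefore lie outside the whole Chomsky hierarchy. More generally, the Medvedev degrees of the spaces of left orders of hyperbolic groups are exactly those of the effectively closed sets. We also show that left-orderability and local indicability are undecidable for hyperbolic groups. The same method gives a Rips construction for actions on the line: every finitely presented group $Q$ is a quotient of a hyperbolic group that has the same actions on the line as $Q$, up to semiconjugacy, and is left-orderable precisely when $Q$ acts nontrivially.
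\end{abstract}

\maketitle

%---------------------------------------

\section{Introduction}

\subsection{Basic definitions, background, and notation}
By an \emph{order} on a group $G$ we mean a total order invariant under left multiplication, and $G$ is \emph{orderable} if it has one. An order is determined by its \emph{positive cone} $G_+=\{g \mid g>1\}$. A group is \emph{locally indicable} if each of its nontrivial finitely generated subgroups maps onto $\ZZ$. Locally indicable groups are orderable, and they form a class closed under extensions. All actions on $\RR$ are by orientation-preserving homeomorphisms. A general reference is~\cite{dnr}.

Fix a finite alphabet and a surjective homomorphism from its free monoid to $G$. A language \emph{represents} its image in $G$. We identify an order with the set of all words representing positive elements, and call it \emph{computable} if this set is decidable. Suppose that $G$ has solvable word problem. If $G_+$ is represented by a recursively enumerable language $L$, then the order is computable: given $g\neq1$, list $L$ until a word for $g$ or for $g^{-1}$ appears.

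Numbering the words turns the set $\LO(G)$ of all orders into a subset of $\{0,1\}^\NN$. A subset of $\{0,1\}^\NN$ is \emph{effectively closed} if its complement is the union of a recursively enumerable family of cylinders. The set $\LO(G)$ is effectively closed whenever $G$ has solvable word problem, in particular when $G$ is hyperbolic. Two sets are \emph{Medvedev equivalent} if one oracle algorithm computes a member of the second set from every member of the first, and another does the reverse.

A \emph{hyperbolic amalgam} is a non-elementary word-hyperbolic group of the form $A*_CB$, where $A$, $B$ and $C$ are finitely generated free groups.

%---------------------------------------

\subsection{The complexity of positive cones}

We study how complicated the positive cones of a given group are forced to be.

Hermiller and \v{S}uni\'c~\cite{hs} proved that a free product of two nontrivial, finitely generated, orderable groups has no positive cone represented by a regular language. For free groups this is sharp, since they have context-free positive cones~\cite{sunic}. Regular cones were later excluded for non-abelian limit groups by Alonso, Antol\'in, Brum and Rivas~\cite{aabr}, and regular quasi-geodesic cones for acylindrically hyperbolic groups by Su~\cite{su}; see also~\cite{ars}. These results rule out the lowest level of the Chomsky hierarchy. They leave open whether every orderable hyperbolic group has a positive cone at some level of it.

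Away from hyperbolic groups more is known. Harrison-Trainor~\cite{ht} constructed a computable orderable group with no computable order. Darbinyan~\cite{darbinyan} constructed a two-generated solvable one, and deduced from an embedding theorem of Bludov and Glass that there is a finitely presented example with solvable word problem. These arguments do not produce hyperbolic groups: the finitely presented example contains the solvable one, which no hyperbolic group does.

The situation for deciding orderability is similar. Among all finitely presented groups it is undecidable by the Adian--Rabin theorem, which says nothing about hyperbolic groups. In a group with solvable word problem, failure of orderability can always be certified by a finite search; Calegari and Dunfield~\cite{cd} did this for the Weeks manifold group. For amalgams, Bludov and Glass~\cite{bg} characterized orderability in terms of compatible families of orders on the factors.

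%---------------------------------------

\subsection{The main result}

We show that passing from free products to amalgams of two free groups removes every upper bound on the complexity of the simplest positive cone, even if the amalgam is hyperbolic.

\begin{theorem}\label{t:main}
For every nonempty effectively closed set $\PP\subseteq\{0,1\}^\NN$ there is an orderable hyperbolic amalgam $G$ such that $\LO(G)$ is Medvedev equivalent to $\PP$.

In particular, there is an orderable hyperbolic amalgam in which no positive cone is represented by a recursively enumerable language, over any finite alphabet.
\end{theorem}

Since $\LO(G)$ is effectively closed for every hyperbolic group $G$, Theorem~\ref{t:main} determines all the Medvedev degrees that occur. For instance, there is a hyperbolic group for which finding an order is exactly as hard as finding a complete consistent extension of Peano arithmetic.

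The existence of an order is also beyond the reach of algorithms.

\begin{theorem}\label{t:undecidable}
There is a computable sequence of finite presentations of hyperbolic amalgams $G_n$, each of which is either locally indicable or not orderable, such that the set of $n$ for which $G_n$ is orderable is undecidable. Hence no algorithm decides whether a hyperbolic group is orderable, and none decides whether it is locally indicable.
\end{theorem}

In particular, the criterion of~\cite{bg} cannot be checked algorithmically, even when both factors are free.

%---------------------------------------

\subsection{Other results and remarks}

Rips~\cite{rips} showed that every finitely presented group $Q$ is a quotient of a hyperbolic group $G$ by a finitely generated normal subgroup. In the versions of Haglund and Wise~\cite{hw} and of Steenbock~\cite{steenbock}, the group $G$ is orderable whatever $Q$ is. In the following version we do not ask the kernel to be finitely generated, and instead $Q$ controls all actions of $G$ on the line.

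\begin{theorem}\label{t:rips}
There is an algorithm that takes a finite presentation of a group $Q$ and produces a hyperbolic amalgam $G$ and an epimorphism $G\to Q$ such that
\begin{enumerate}
\item[(a)] the kernel has a fixed point in every action of $G$ on $\RR$;
\item[(b)] $G$ is orderable if and only if $Q$ has a nontrivial orderable quotient.
\end{enumerate}
\end{theorem}

Two actions on $\RR$ are \emph{semiconjugate} if there is an equivariant nondecreasing map $\RR\to\RR$ that is unbounded in both directions.

\begin{corollary}\label{c:actions}
In Theorem~\ref{t:rips}, every action of $G$ on $\RR$ without a global fixed point is semiconjugate to an action that factors through $Q$. In particular, there is a non-elementary orderable hyperbolic group all of whose actions on $\RR$ without a global fixed point are semiconjugate to actions by integer translations.
\end{corollary}

All three theorems rest on one lemma. Given an epimorphism $\chi:Q\to\{\pm1\}$, call an element of $Q$ \emph{odd} if $\chi$ sends it to $-1$.

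\begin{lemma}\label{l:key}
There is an algorithm that takes a finite presentation $\langle X\mid R\rangle$ of a group $Q$ and an epimorphism $\chi:Q\to\{\pm1\}$, and produces a hyperbolic amalgam $G=G(Q,\chi)$, whose generators include $X$, and an epimorphism $\pi:G\to Q$ with nontrivial kernel and with $\pi(x)=x$ for $x\in X$. Calling $g\in G$ odd when $\pi(g)$ is odd, we have the following.
\begin{enumerate}
\item[(a)] In every action of $G$ on $\RR$, the set $Z$ of points fixed by $\ker\pi$ is nonempty, and no odd element preserves a component of $\RR\setminus Z$.
\item[(b)] The subgroup $G_0=\ker\chi\pi$, of index two, is locally indicable and has a computable order.
\item[(c)] If $Q$ is locally indicable, then so is $G$.
\end{enumerate}
\end{lemma}

The relators of $Q$ do not hold in $G$. The relations of $G$ only force certain elements to move every point of the line in the same direction, and this suffices to make the relators act trivially on $Z$. They exploit a familiar observation, used for instance in~\cite{steenbock} to destroy orderability: in any order, either $p$ and $q$ have the same sign or $p$ and $q^{-1}$ do. The trefoil group lets us impose such relations while keeping an order. To prove Theorems~\ref{t:main} and~\ref{t:rips} we then encode tilings in the group $Q$, using central extensions of triangle groups of the kind considered by Bergman~\cite{bergman}.

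\begin{remark}
In our amalgams $C$ is malnormal in $B$. By~\cite{kapovich} it is then quasiconvex in $G$, so $G$ is virtually compact special by Wise's hierarchy theorem~\cite{wise}, and hence linear over $\ZZ$. Moreover, by Lemma~\ref{l:key}(b), every group in Theorems~\ref{t:main} and~\ref{t:undecidable} has a subgroup of index two with a computable order. Neither theorem can be detected by properties that hold only virtually.
\end{remark}

%---------------------------------------

\section{Proofs}

Every order on a nontrivial countable group $G$ has a \emph{dynamical realization}. This is an action on $\RR$ without a global fixed point in which $0$ has trivial stabilizer and $g\cdot0>0$ exactly when $g>1$. Conversely, every group that acts faithfully on $\RR$ is orderable; see~\cite{dnr}. We will pass to quotients in the following way.

\begin{lemma}\label{l:induced}
Let $G$ act on $\RR$ without a global fixed point, and let $N$ be a normal subgroup whose fixed set $Z$ is nonempty. Then the action of $G/N$ on $Z$ extends to an action on $\RR$, called the \emph{induced action}, which is semiconjugate to the given one. A subgroup with a fixed point in the induced action has a fixed point in $Z$.
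\end{lemma}

\begin{proof}
The set $Z$ is closed and invariant. It is unbounded in both directions, since a largest or smallest point would be a global fixed point. Extend the action affinely over the components of $\RR\setminus Z$. The map $\omega\mapsto\max\{\omega'\in Z\mid\omega'\le\omega\}$ is a semiconjugacy, and it sends a point fixed by a subgroup in the induced action to a point of $Z$ fixed by that subgroup.
\end{proof}

We now construct the group in Lemma~\ref{l:key}. Let
\[
 P=\langle b,c\mid b^2=c^3\rangle
\]
be the trefoil group. Its abelianization is $\ZZ$, with $b\mapsto3$ and $c\mapsto2$, and its commutator subgroup $P'$ is free of rank two. Fix a basis $\mathbf p,\mathbf q$ of $P'$. Put
\[
 v_1=pqp,\qquad v_2=p^{-2}q^{-2}p^{-2},\qquad v_3=p^3q^{-3}p^3,\qquad v_4=p^{-4}q^4p^{-4}.
\]
Since $b^{-1}=bc^{-3}$ and $c=b^2c^{-2}$, every element of $P$ is a positive word in $b$ and $c^{-1}$. Fix, once and for all, nonempty positive words $a_1,\dots,a_4$ in two letters such that
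\[
 a_k(b,c^{-1})=v_k(\mathbf p,\mathbf q)\quad\text{in }P .
\]
The right side lies in $P'$, so both letters occur in each $a_k$.

Let $Q=\langle X\mid R\rangle$ and $\chi$ be given. We may assume that $R$ consists of distinct nontrivial elements of the free group on $X$. Let $F$ be the free group on $X\sqcup\{b\}$, and let
\[
 Y=\{b\}\ \cup\ \{x^{-1}b^{\chi(x)}x\mid x\in X\}\ \cup\ \{rb\mid r\in R\}\ \subseteq F .
\]
Define $G=G(Q,\chi)$ to be the group with generators $X$, $b$, $c$ and $p_y,q_y$ for $y\in Y$, and with relations
\begin{equation}\label{e:G}
 a_k(y,c^{-1})=v_k(p_y,q_y)\qquad(y\in Y,\ 1\le k\le4).
\end{equation}

The group $P$ has an automorphism of order two that inverts $b$ and $c$. Use it to form $D=P\rtimes\{\pm1\}$ and, through $\chi$, the group $P\rtimes Q$. Send $X$, $b$ and $c$ to the elements of $P\rtimes Q$ with the same names, each $p_y$ to $\mathbf p$, and each $q_y$ to $\mathbf q$. Every $y\in Y$ goes to $b$, so the relations~\eqref{e:G} are respected. We obtain epimorphisms
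\[
 \psi:G\to P\rtimes Q,\qquad \pi:G\to Q,\qquad \varphi:G\to D,
\]
the last two factoring through the first. The kernel of $\pi$ is the normal closure of $R$ and the elements $b,c,p_y,q_y$.

Let $A=F*\langle c\rangle$, let $B_y$ be the free group on $p_y,q_y$, and let $B$ be the free product of the groups $B_y$.

\begin{lemma}\label{l:amalgam}
The elements $v_k(p_y,q_y)$ freely generate a malnormal subgroup of $B$, and the elements $a_k(y,c^{-1})$ freely generate a subgroup of $A$. Consequently $G$ is a hyperbolic amalgam $A*_CB$.
\end{lemma}

\begin{proof}
For each $y$, take a path with vertices $-4,\dots,4$ and with an edge labeled $p_y$ from $i$ to $i+1$. For $1\le k\le4$, join $k$ to $-k$ by an arc of $k$ edges labeled $q_y$, all directed the same way, so that $v_k(p_y,q_y)$ labels a loop at $0$. Glue these graphs together at the vertex $0$. The resulting graph is folded, and the loops $v_k(p_y,q_y)$ form a basis of its fundamental group. So these elements are independent in $B$.

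For malnormality it suffices to show that a nontrivial cyclically reduced word labels a closed path at no more than one vertex; see~\cite{kapovich-m}. Suppose that such a word labels a closed path. The $p$-edges form a tree and the $q$-edges form a forest. Hence, after a cyclic permutation, the word begins with a maximal syllable $q_y^m$ and ends with a letter other than $q_y^{\pm1}$. This syllable must be read along an entire arc, because the interior vertices of an arc meet no other edges. The arc is determined by $y$ and $|m|$, and its starting end by the sign of $m$. Thus the word determines the starting vertex.

Next, let $C_y\le A$ be generated by the four elements $a_k(y,c^{-1})$. The map $A\to D$ sends them to the independent elements $v_k(\mathbf p,\mathbf q)$. So they form a basis of $C_y$, and $C_y$ embeds in $P'$. A nontrivial element of $C_y$ cannot have the form $c^iy^jc^l$. Indeed, $c^ib^jc^l\in P'$ gives $2(i+l)+3j=0$, so $j$ is even and $c^ib^jc^l=c^{i+l+3j/2}=1$. Therefore a nontrivial element of $C_y$ has normal form
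\[
 c^{i}\,y^{j_1}c^{m_1}\cdots c^{m_{s-1}}y^{j_s}\,c^{l}
\]
in $F*\langle c\rangle$, where $s\ge2$ and all exponents except possibly $i$ and $l$ are nonzero.

If $y\ne y'$ and $j,j'\ne0$, then $y^j(y')^{j'}\ne1$. Otherwise the image in $D$ would give $j'=-j$, and uniqueness of roots in $F$ would give $y=y'$. Now consider a product of nontrivial elements of the groups $C_y$ in which consecutive factors have different indices. At each junction, either a nontrivial power of $c$ remains, or two syllables $y^j$ and $(y')^{j'}$ merge into a nontrivial element of $F$. Since $s\ge2$, no syllable takes part in two such mergers. The product is therefore nontrivial, and the groups $C_y$ generate their free product.

Thus~\eqref{e:G} presents an amalgam $A*_CB$. An amalgam of two hyperbolic groups along a subgroup that is quasiconvex in both and malnormal in one is hyperbolic~\cite{bf},~\cite[Theorem~2]{km}. Finitely generated subgroups of free groups are quasiconvex, so $G$ is hyperbolic. It is non-elementary because it contains $A$.
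\end{proof}

\begin{lemma}\label{l:kernel}
The group $K=\ker\varphi$ is free and has a recursively enumerable basis.
\end{lemma}

\begin{proof}
The group $G$ is the fundamental group of a star-shaped tree of groups with center $A$, leaves $B_y$ and edge groups $C_y$. We let $K$ act on its Bass--Serre tree. Since $\varphi$ maps each $B_y$ isomorphically onto $P'$, the stabilizers in $K$ of the edges and of the vertices $gB_y$ are trivial. Since $\varphi(A)=D$, the vertices $gA$ form a single $K$-orbit.

Choose an odd $x_0\in X$. The set
\[
 S=\{(bc^{-1})^nx_0^\epsilon\mid n\in\ZZ,\ \epsilon\in\{0,1\}\}\subseteq A
\]
maps bijectively to $D/P'$. Let $U_y$ be a decidable left transversal of $C_y$ in $B_y$ that contains $1$. For $u\in U_y$, compute a word $\hat u$ in $b,c$ with $\varphi(\hat u)=\varphi(u)$, taking $\hat1=1$. The edges $s\hat uC_y$, for $y\in Y$, $s\in S$ and $u\in U_y$, represent the $K$-orbits of edges without repetition. Those with $u=1$ form a lift of a maximal tree of the quotient graph. The element $su\hat u^{-1}s^{-1}$ of $K$ carries the endpoint $s\hat uB_y$ of any other such edge to the vertex $sB_y$ of this lift. By Bass--Serre theory~\cite{serre}, $K$ is the free product of $K\cap A$ and the free group with basis
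\[
 \{su\hat u^{-1}s^{-1}\mid y\in Y,\ s\in S,\ u\in U_y\setminus\{1\}\}.
\]
Finally, $K\cap A$ is the kernel of a map from a free group to a group with solvable word problem, so a Schreier basis for it can be enumerated.
\end{proof}

For an action on $\RR$, let $\sigma_\omega(g)\in\{-1,0,1\}$ denote the sign of $g\omega-\omega$. We use the following observation repeatedly. If $g_i\omega\ge\omega$ for all $i$, then $g_1\cdots g_n\omega\ge\omega$, with equality only if every $g_i$ fixes $\omega$. The same holds with the inequalities reversed.

\begin{lemma}\label{l:signs}
In every action of $G$ on $\RR$ we have $\sigma_\omega(y)=\sigma_\omega(c)$ for all $y\in Y$ and $\omega\in\RR$. If this sign is zero, then $p_y$ and $q_y$ fix $\omega$.
\end{lemma}

\begin{proof}
Suppose that the two signs are different or are both zero. We show that $p=p_y$, $q=q_y$, $y$ and $c$ all fix $\omega$, which proves both claims. Reversing the orientation if necessary, we may assume that $y\omega\ge\omega$ and $c^{-1}\omega\ge\omega$. By~\eqref{e:G}, $v_k\omega\ge\omega$ for all $k$.

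Suppose that $p$ and $q$ do not both fix $\omega$. If they do not move $\omega$ in opposite directions, then $v_1$ and $v_2^{-1}$, which are positive words in $p$ and $q$ involving both, move $\omega$ strictly in the same direction. If they do, then the same is true of $v_3$ and $v_4^{-1}$, which are positive words in $p$ and $q^{-1}$. In either case some $v_k$ moves $\omega$ to the left, a contradiction.

So $p$ and $q$ fix $\omega$, and hence so does $a_1(y,c^{-1})$. Both letters occur in $a_1$, so $y$ and $c$ fix $\omega$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:key}]
The presentation~\eqref{e:G} is computed from the input. By Lemma~\ref{l:amalgam} it defines a hyperbolic amalgam, and $1\ne b\in\ker\pi$.

(a) Since $b\in Y$, Lemma~\ref{l:signs} gives $\sigma_\omega(y)=\sigma_\omega(b)$ for all $y\in Y$. For $y=x^{-1}b^{\chi(x)}x$ this says that
\begin{equation}\label{e:flip}
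 \sigma_{x\omega}(b)=\chi(x)\,\sigma_\omega(b).
\end{equation}
Hence $\Fix(b)$ is invariant under $X$. By Lemma~\ref{l:signs}, it is fixed pointwise by $c$, by all $p_y$ and $q_y$, and by $rb$, and hence by $r$, for $r\in R$. Thus $\Fix(b)$ is invariant under $G$ and is fixed pointwise by a set of normal generators of $\ker\pi$. It follows that $\Fix(b)=Z$.

The function $\omega\mapsto\sigma_\omega(b)$ is a nonzero constant on each component of $\RR\setminus Z$, and $\ker\pi$ preserves each component. Together with~\eqref{e:flip}, this gives $\sigma_{g\omega}(b)=\chi\pi(g)\,\sigma_\omega(b)$ for all $g\in G$. So no odd element preserves a component. Odd elements exist, so $\RR$ itself is not a component, and $Z\ne\emptyset$.

(b) The group $G_0=\varphi^{-1}(P)$ has the normal series
\[
 1\le K\le\varphi^{-1}(P')\le G_0,
\]
whose factors $K$, $P'$ and $\ZZ$ are free. So $G_0$ is locally indicable. Membership in each term of the series is decidable. Since $G$ and $P$ have solvable word problem, an element of $K$ or of $P'$ can be rewritten, by exhaustive search, in the basis of Lemma~\ref{l:kernel} or in the basis $\mathbf p,\mathbf q$. Its sign in the Magnus order associated with the enumerated basis can then be computed. Combining the orders on the three factors lexicographically gives a computable order on $G_0$.

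(c) The kernel of $\psi$ is contained in $K$ and is therefore free. If $Q$ is locally indicable, then so is $P\rtimes Q$, and hence so is $G$.
\end{proof}

The next lemma translates between orders on $G$ and actions of $Q$.

\begin{lemma}\label{l:orders}
Let $G=G(Q,\chi)$, and fix a computable order on $G_0$.
\begin{enumerate}
\item[(a)] Suppose that $Q$ acts on a totally ordered set, preserving the order, and that $\omega$ is a point fixed by no odd element. Then
\[
 \{g\in G\mid\pi(g)\omega>\omega\}\ \cup\ \{g\in(G_0)_+\mid\pi(g)\omega=\omega\}
\]
is a positive cone in $G$.
\item[(b)] For every order on $G$ there is an action of $Q$ on $\RR$ such that, for every odd $g\in G$, we have $\pi(g)\cdot0>0$ if $g>1$, and $\pi(g)\cdot0<0$ if $g<1$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), the stabilizer of $\omega$ in $G$ lies in $G_0$. So the displayed semigroup contains exactly one of $g$ and $g^{-1}$ for each $g\ne1$, and it does not contain $1$.

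For (b), take a dynamical realization of the order, and let $Z$ be as in Lemma~\ref{l:key}(a). Since $\ker\pi\ne1$, the point $0$ lies in a component $I$ of $\RR\setminus Z$. If $g$ is odd, then $gI$ is disjoint from $I$. It lies to the right of $I$ if $g>1$, and to the left if $g<1$. In the induced action of Lemma~\ref{l:induced}, $\pi(g)$ also carries $I$ to $gI$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:undecidable}]
Let $H$ be a finitely presented group with unsolvable word problem, and let $E$ be the free group on its generators. Mihailova's subgroup
\[
 M=\{(u,u')\in E\times E\mid u=u'\text{ in }H\}
\]
is finitely generated~\cite[Section~IV.4]{ls}. Hence the HNN extension
\[
 \Lambda=\langle E\times E,\ \tau\mid[\tau,m]=1\ (m\in M)\rangle
\]
is finitely presented. The kernel of the retraction $\Lambda\to E\times E$ that kills $\tau$ acts freely on the Bass--Serre tree, so $\Lambda$ is locally indicable. By Britton's lemma, $g_u=[\tau,(u,1)]$ is trivial exactly when $u=1$ in $H$.

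For each $u\in E$, let $Q_u=\langle\Lambda,t\mid t^2=g_u\rangle$, with $\chi(t)=-1$ and $\chi(\Lambda)=1$, and let $G_u=G(Q_u,\chi)$. If $u=1$ in $H$, then $t$ is an odd element of order two, so it acts trivially in every action of $Q_u$ on $\RR$. By Lemma~\ref{l:orders}(b), $G_u$ is not orderable.

Suppose that $u\ne1$ in $H$. Howie proved that the quotient of a free product of two locally indicable groups by one cyclically reduced relator of length at least two, which is not a proper power, is locally indicable~\cite[Theorem~4.2]{howie}. This applies to the relator $t^2g_u^{-1}$ in $\Lambda*\langle t\rangle$. So $Q_u$ is locally indicable, and by Lemma~\ref{l:key}(c) so is $G_u$. Enumerating the elements $u$ gives the required sequence.
\end{proof}

For the remaining theorems we use translation numbers; see~\cite[Section~2.3]{scl}. Let $f$ be a homeomorphism of an open interval with no fixed point. Conjugating $f$ to the unit translation of $\RR$ defines the translation number $\rot_f$ on the group of increasing homeomorphisms that commute with $f$. It satisfies $\rot_f(f)=1$, it is additive on commuting elements, it vanishes exactly on the elements that have a fixed point, and
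\begin{equation}\label{e:defect}
 |\rot_f(gh)-\rot_f(g)-\rot_f(h)|\le1 .
\end{equation}
If $f'$ commutes with $f$ and has no fixed point, then $\rot_f=\rot_f(f')\rot_{f'}$ on the elements commuting with both. Finally, suppose that $f$ moves points to the right. If $g\omega\ge f^m\omega$ for some $\omega$, then $\rot_f(g)\ge m$, and similarly for $\le$.

Let
\[
 T=\langle\alpha,\beta,\gamma\mid\alpha^5=\beta^5=\gamma^5=\alpha\beta\gamma\rangle,\qquad z=\alpha\beta\gamma .
\]
The element $z$ is a power of each generator. So it is central, and in any action on an interval its fixed points are the global fixed points of $T$.

\begin{lemma}\label{l:dominant}
Let a finite direct product $\prod_\theta T_\theta$ of copies of $T$ act on an open interval without a global fixed point. Then exactly one of the central elements $z_\theta$ has no fixed point.
\end{lemma}

\begin{proof}
If an increasing homeomorphism has a fixed point, then it has one in every nonempty closed invariant set, since the forward or backward orbit of any point converges. By induction, finitely many commuting increasing homeomorphisms that each have a fixed point have a common one. Hence some $z_\theta$ has no fixed point.

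Suppose that the central elements $z,z'$ of two different factors $T,T'$ both have no fixed point. Since $\rot_z(z')\rot_{z'}(z)=1$, we may assume that $|\rot_{z'}(z)|\ge1$. The generator $\alpha'$ of $T'$ has no fixed point and commutes with $T$, and $\lambda=\rot_{\alpha'}(z)=5\rot_{z'}(z)$ satisfies $|\lambda|\ge5$. Each of $\alpha,\beta,\gamma$ has translation number $\lambda/5$ with respect to $\alpha'$. Since $\alpha\beta=\gamma^4$, we get
\[
 |\rot_{\alpha'}(\alpha\beta)-\rot_{\alpha'}(\alpha)-\rot_{\alpha'}(\beta)|=2|\lambda|/5\ge2 ,
\]
which contradicts~\eqref{e:defect}.
\end{proof}

Let $Q=\langle X\mid R\rangle$ be finitely presented. A \emph{tile set} is a finite nonempty set $\Theta$ together with two maps $\ell_x,r_x$ from $\Theta$ to a finite set of colors, for each $x\in X$. A \emph{tiling} of a quotient $\bar Q$ of $Q$ is a map $\xi:\bar Q\to\Theta$ such that
\[
 r_x(\xi(w))=\ell_x(\xi(xw))\qquad(w\in\bar Q,\ x\in X).
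\]
For $\ZZ^2$ with its standard generators these are the usual Wang tilings.

Take a copy $T_\theta$ of $T$ for each $\theta\in\Theta$, and put $z(S)=\prod_{\theta\in S}z_\theta$ for $S\subseteq\Theta$. Let $Q_\Theta$ be the quotient of $Q*\bigl(\prod_\theta T_\theta\bigr)*\langle t\rangle$ by the relations
\begin{equation}\label{e:tiles}
 t^2=z(\Theta),\qquad x\,z(r_x^{-1}(\kappa))\,x^{-1}=z(\ell_x^{-1}(\kappa)),
\end{equation}
for all $x\in X$ and all colors $\kappa$. This group is finitely presented. Multiplying the second relation over all colors shows that $\zeta=z(\Theta)$ commutes with $X$, so $\zeta$ is central in $Q_\Theta$. Killing $t$ and the groups $T_\theta$ gives a retraction $\rho:Q_\Theta\to Q$. Define $\chi:Q_\Theta\to\{\pm1\}$ by sending $t$ to $-1$ and all other generators to $1$.

\begin{lemma}\label{l:action-to-tiling}
Let $Q_\Theta$ act on $\RR$. Then $\ker\rho$ fixes $\Fix(\zeta)$ pointwise. If $\omega\notin\Fix(\zeta)$, then for each $w\in Q$ there is exactly one tile $\theta=\xi(w)$ such that $t$ and $t^{-3}z_\theta^3$ move $w\omega$ in the same direction, and $\xi$ is a tiling of $Q$. If $\Fix(\zeta)$ is empty, then $\xi$ is constant.
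\end{lemma}

\begin{proof}
Let $J$ be a component of the complement of the set of global fixed points of $\prod_\theta T_\theta$. By Lemma~\ref{l:dominant}, there is exactly one tile $d(J)$ such that $z_{d(J)}$ has no fixed point in $J$. By additivity of translation numbers with respect to $z_{d(J)}$,
\begin{equation}\label{e:dominant}
 z(S)\text{ has no fixed point in }J\iff d(J)\in S .
\end{equation}
Taking $S=\Theta$, we see that $\Fix(\zeta)$ is the set of global fixed points of $\prod_\theta T_\theta$. It is invariant under $Q_\Theta$ because $\zeta$ is central, and it is fixed pointwise by $t$ because $t^2=\zeta$. Hence it is fixed pointwise by $\ker\rho$.

The group $Q_\Theta$ permutes the components $J$. Let $x\in X$ and $\kappa=r_x(d(J))$. By~\eqref{e:dominant} and~\eqref{e:tiles}, the element $z(\ell_x^{-1}(\kappa))$ has no fixed point in $xJ$, so $\ell_x(d(xJ))=\kappa$. Therefore $w\mapsto d(wJ)$ is a tiling of $Q$, and it is constant if $J=\RR$.

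It remains to identify $d(J)$ as in the statement. Reversing the orientation if necessary, assume that $t$, and hence $\zeta$, moves the points of $J$ to the right. On $J$ we have $\rot_\zeta(z_\theta)=0$ for $\theta\ne d(J)$, and so $\rot_\zeta(z_{d(J)})=1$. For any $\omega\in J$ this gives
\[
 z_\theta^3\omega<\zeta\omega<t^3\omega\quad(\theta\ne d(J)),\qquad
 z_{d(J)}^3\omega>\zeta^2\omega>t^3\omega .
\]
So $t^{-3}z_\theta^3$ moves $\omega$ to the right exactly when $\theta=d(J)$.
\end{proof}

\begin{lemma}\label{l:tiling-to-order}
If an orderable quotient $\bar Q$ of $Q$ has a tiling $\xi$, then $G(Q_\Theta,\chi)$ is orderable. For $\bar Q=Q=\ZZ^2$, a single oracle algorithm computes an order from any tiling $\xi$.
\end{lemma}

\begin{proof}
The group
\[
 \hat T=\langle\hat t,\hat\beta,\hat\delta\mid\hat t^{\,2}=\hat\beta^5=\hat\delta^{10}=\hat t\hat\beta\hat\delta\rangle
\]
is the preimage of the $(2,5,10)$ triangle group in the universal cover of $\mathrm{PSL}_2(\RR)$~\cite[Section~3]{milnor}. It acts faithfully on the universal cover of the real projective line, and the triangle group can be realized by matrices with algebraic entries. Comparing lexicographically the images of lifts of three distinct rational points gives a computable order on $\hat T$.

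Write $\hat z=\hat t^{\,2}$, a central element. We have
\[
 (\hat t\hat\beta\hat t^{-1})\,\hat\beta\,\hat\delta^2=\hat z^{-1}(\hat t\hat\beta)^2\hat\delta^2=\hat z^{-1}(\hat z\hat\delta^{-1})^2\hat\delta^2=\hat z .
\]
So $\alpha\mapsto\hat t\hat\beta\hat t^{-1}$, $\beta\mapsto\hat\beta$, $\gamma\mapsto\hat\delta^2$ defines a homomorphism $\iota:T\to\hat T$ with $\iota(z)=\hat z$. There is also a homomorphism $\hat\chi:\hat T\to\{\pm1\}$ that sends $\hat t$ and $\hat\delta$ to $-1$ and $\hat\beta$ to $1$. It is trivial on $\iota(T)$.

Order $\bar Q\times\hat T$ lexicographically, comparing first coordinates first. For $x\in X$ and $g\in T_\theta$, put
\begin{gather*}
 x\cdot(w,s)=(xw,s),\qquad t\cdot(w,s)=(w,\hat ts),\\
 g\cdot(w,s)=\begin{cases}(w,\iota(g)s)&\text{if }\xi(w)=\theta,\\(w,s)&\text{otherwise.}\end{cases}
\end{gather*}
These maps preserve the order. Different groups $T_\theta$ have disjoint supports, so they commute. The element $z(S)$ multiplies the second coordinate by $\hat z$ when $\xi(w)\in S$, and does nothing otherwise. Since $\xi$ is a tiling, the relations~\eqref{e:tiles} hold, and we have an action of $Q_\Theta$.

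Each $g\in Q_\Theta$ multiplies the function $(w,s)\mapsto\hat\chi(s)$ by $\chi(g)$, as one checks on the generators. So no odd element fixes $(1,1)$, and Lemma~\ref{l:orders}(a) provides an order on $G(Q_\Theta,\chi)$. When $\bar Q=\ZZ^2$ with the lexicographic order, the image of $(1,1)$ under a word is computed letter by letter by querying $\xi$, and it can then be compared with $(1,1)$. As the order on $G_0$ is computable, this decides membership in the positive cone.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Simpson~\cite{simpson} proved that every nonempty effectively closed subset of $\{0,1\}^\NN$ is Medvedev equivalent to a subshift of finite type on $\ZZ^2$. Such a subshift is conjugate, by block codes, to the set of tilings by some Wang tile set $\Theta$. Let $Q=\ZZ^2$ and $G=G(Q_\Theta,\chi)$. It suffices to show that $\LO(G)$ is Medvedev equivalent to the set of tilings. By Lemma~\ref{l:tiling-to-order}, $G$ is orderable, and one algorithm computes an order from any tiling.

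Conversely, let an order on $G$ be given, and consider the action of $Q_\Theta$ from Lemma~\ref{l:orders}(b). The element $t$ is odd, so it moves $0$, and hence $0\notin\Fix(\zeta)$. Let $\xi$ be the tiling given by Lemma~\ref{l:action-to-tiling} for $\omega=0$. Write $w\in\ZZ^2$ as a word in the generators, and regard
\[
 w^{-1}tw\qquad\text{and}\qquad w^{-1}t^{-3}z_\theta^3w
\]
as elements of $G$. Both are odd, so their signs in the order are the directions in which $t$ and $t^{-3}z_\theta^3$ move $w\cdot0$. Thus $\xi(w)$ is the unique tile $\theta$ for which these two elements have the same sign. This is an algorithm computing $\xi$ from the order.

For the last assertion, take a tile set that tiles $\ZZ^2$ but has no computable tiling~\cite{myers}. Then $G$ is orderable and has no computable order. Since $G$ has solvable word problem, none of its positive cones is represented by a recursively enumerable language.
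\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:rips}]
Let $x_1,\dots,x_m$, with $m\ge1$, be the generators of $Q$. Take $\Theta=\{1,\dots,m\}\times\{0,1\}$, with colors
\begin{gather*}
 \ell_{x_i}(i,\epsilon)=(i,\epsilon),\qquad r_{x_i}(i,\epsilon)=(i,1-\epsilon),\\
 \ell_{x_j}(i,\epsilon)=r_{x_j}(i,\epsilon)=i\quad(j\ne i).
\end{gather*}
No tiling is constant. On the other hand, every quotient $\bar Q$ in which some $x_i$ has infinite order has a tiling: use only the tiles $(i,0)$ and $(i,1)$, alternating along each coset $\langle x_i\rangle w$. Let $G=G(Q_\Theta,\chi)$, with the epimorphism $\rho\pi:G\to Q$.

(a) We may assume that the action of $G$ has no global fixed point. By Lemma~\ref{l:key}(a), the fixed set $Z$ of $\ker\pi$ is nonempty, so there is an induced action of $Q_\Theta$. Since no tiling is constant, Lemma~\ref{l:action-to-tiling} shows that $\ker\rho$ has a fixed point in the induced action. By Lemma~\ref{l:induced} it has one in $Z$, and that point is fixed by $\ker\rho\pi$.

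(b) In a nontrivial orderable quotient of $Q$, some $x_i$ has infinite order. So this quotient has a tiling, and $G$ is orderable by Lemma~\ref{l:tiling-to-order}. Conversely, suppose that $G$ is orderable. Applying (a) and Lemma~\ref{l:induced} to a dynamical realization gives an action of $Q$ on $\RR$ without a global fixed point. The image of $Q$ in this action is a nontrivial orderable quotient.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:actions}]
The first statement follows from Theorem~\ref{t:rips}(a) and Lemma~\ref{l:induced}. For the second, take $Q=\ZZ$. An action of $\ZZ$ on $\RR$ without a global fixed point is conjugate to an action by integer translations.
\end{proof}

\end{document}
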